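\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\dist{\operatorname{dist}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{ques}[lem]{Question}

\begin{document}

\title{Integrability of dynamical Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diller and Guedj showed that the Green currents $T^\pm$ of a 1-stable
bimeromorphic surface map intersect in a mixing measure, provided that the Green
function $g^+$ is integrable with respect to $T^-$. They asked whether this is
always so. We prove that, however recurrent the points of indeterminacy may be,
integrability can fail only along finitely many curves, each periodic or collapsed
in both directions of time. When there is no such curve, their theorem holds with
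no integrability hypothesis. In general the answer to their question is negative:
we give Cremona maps for which integrability fails on every smooth 1-stable model.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a bimeromorphic self-map of a compact K\"ahler surface $(X,\Omega)$,
with dynamical degree $\lambda>1$. After blowing up one can assume that $f$ is
\emph{1-stable}, i.e. that $(f^n)^*=(f^*)^n$ on $H^{1,1}(X)$ [DF]. The forms
$\lambda^{-n}(f^{\pm n})^*\Omega$ then converge to multiples of the Green currents
$T^\pm=\omega^\pm+dd^cg^\pm$. The classical definition
$\mu_f=T^+\wedge T^-:=\omega^+\wedge T^-+dd^c(g^+T^-)$ of their intersection
requires that
\begin{equation}\tag{L}
g^+\in L^1(T^-\wedge\Omega).
\end{equation}
Diller and Guedj proved that under (L) the measure $\mu_f$ is invariant and mixing
and gives no mass to curves [DG, Theorem B]. They asked whether (L) always holds
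[DG, Question 5.1].

The general results in this direction restrict the speed at which the orbit of the
indeterminacy set $I_f$ approaches $I_{f^{-1}}$. Bedford and Diller [BD] assume
that the series $\sum\lambda^{-n}\log\dist(I_{f^{-1}},f^{-n}I_f)$ converges.
Jonsson and Reschke [JR] verified this, up to conjugacy, for maps defined over
number fields. When the classes of $T^\pm$ are K\"ahler, the weight $\lambda^{-n}$
can be lowered to $\lambda^{-2n}$ [DG, Theorem 4.1]. Such conditions can fail, as
Favre discovered [F]. For a variant of his example, (L) is checked in [DG] by
means of an auxiliary invariant line. Other constructions of the measure avoid (L)
under different hypotheses [Du], [DDG], and in [DDG] the validity of (L) is left
open even for some explicit maps.

We show that the obstruction to (L) lies in a finite set of curves. Call an
irreducible curve $D\subset X$ \emph{stagnant} if its strict transforms $f^n(D)$,
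$n\in\Z$, include only finitely many curves. Thus $D$ is either \emph{periodic} or
\emph{doubly collapsed}, the latter meaning that $f^n(D)$ is a point whenever $|n|$
is large. Let $N_f$ be the closed set of points near which $g^+$ is not integrable
with respect to $T^-\wedge\Omega$.

\vskip.3cm
\noindent{\bf Theorem A.}
{\it For every 1-stable bimeromorphic surface map with $\lambda>1$, the set $N_f$
is a finite (possibly empty) union of stagnant curves.}
\vskip.3cm

In particular $T^+\wedge T^-$ is always defined, in the classical sense, on a
dense Zariski open set. Nothing is assumed about the orbits of the points of
indeterminacy. This gives the following strengthening of the theorem of Diller and
Guedj.

\vskip.3cm
\noindent{\bf Theorem B.}
{\it Condition {\rm(L)} holds as soon as each stagnant curve has one point outside
$N_f$, for instance a point near which $g^+$ or $g^-$ is bounded. In particular,
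if $f$ has no stagnant curve, then $\mu_f$ is a well-defined invariant probability
measure which is mixing and gives no mass to curves.}
\vskip.3cm

One would like to conclude that $N_f$ is always empty, at least after a birational
change of coordinates. Both statements are false.

\vskip.3cm
\noindent{\bf Theorem C.}
{\it Let $d\geq2$, let $\theta\in\R$ be irrational, and set
$$
f(x,y)=\left(2\cos\pi\theta-\frac{x^{d-1}}{x^d-y^d},\
\frac{2x^{d-2}y}{x^d-y^d}\right).
$$
Then $f$ is a 1-stable birational map of $\P^2$ with $\lambda=d$.
\begin{enumerate}
\item On $\P^2$, {\rm(L)} holds if and only if
$\sum_{k\geq1}d^{-2k}\log|\sin k\pi\theta|>-\infty$. Otherwise $N_f$ is the line
at infinity.
\item If $d=2$, then for every irrational $\theta$ the map $f$ is conjugate to a
1-stable map of $\P^1\times\P^1$ which satisfies {\rm(L)}.
\item If $d\geq3$ and the series diverges, then {\rm(L)} fails for every 1-stable
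map of a smooth compact surface birationally conjugate to $f$.
\end{enumerate}}
\vskip.3cm

The series diverges for a residual set of $\theta$. So doubly collapsed curves
cannot be left out of Theorem A, and the weight $\lambda^{-2n}$ of [DG] is optimal
for (L). We have not been able to decide whether a periodic curve can belong to
$N_f$.

The idea behind Theorem A is the following. If the natural approximations of
$-g^+T^-$ had unbounded mass, then after rescaling they would converge to a
positive $dd^c$-closed current whose iterates, forward and backward, all have
bounded mass. Since $\lambda>1$, such a current can live only on stagnant curves.
Section 1 deals with the geometry of these curves, using an inequality of the kind
introduced by Xie [X]. Section 2 contains the rescaling argument. Theorems A and B
are proved in Section 3, and Theorem C in Section 4.

\section{Stagnant curves}

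We write $f_*=(f^{-1})^*$ and $I_f^\infty=\bigcup_{n\geq1}I_{f^n}$. The letters
$c,C$ denote positive constants which may change from line to line. We use the
following facts from [DF], [BD, \S2] and [DG, \S2].

\begin{enumerate}
\item[(F1)] The map $f$ is 1-stable if and only if
$I_f^\infty\cap I_{f^{-1}}^\infty=\emptyset$. A curve collapsed by a forward
(resp. backward) iterate is then collapsed by all further ones.
\item[(F2)] The operators $f^*$ and $f_*$ on $H^{1,1}(X)$ are adjoint. They have
$\lambda$ as a simple eigenvalue, with nef eigenclasses $\{\omega^+\}$ and
$\{\omega^-\}$ normalized by $\{\omega^+\}\cdot\{\omega^-\}=1$. Their other
eigenvalues have modulus at most $1$. Hence $f_*^n\alpha$ grows at most
polynomially if $\{\omega^+\}\cdot\alpha=0$.
\item[(F3)] One has $\lambda^{-n}(f^{\pm n})^*\Omega\to c_\pm T^\pm$ with
$c_\pm>0$, and $g^\pm=\sum_{j\geq0}\lambda^{-j}\gamma^\pm\circ f^{\pm j}$. Here
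$\gamma^\pm\leq0$ is smooth off $I_{f^{\pm1}}$ and
$\lambda^{-1}(f^{\pm1})^*\omega^\pm=\omega^\pm+dd^c\gamma^\pm$.
\item[(F4)] If $S=\omega^\pm+dd^cv$ is positive and $(f^{\pm1})^*S=\lambda S$,
then $g^\pm\geq v-C$. This is Sibony's argument, Step 2 in the proof of
[DG, Theorem 2.4].
\end{enumerate}

If $X$ is not rational, then $f$ descends to an automorphism of the minimal model
of $X$ [DF]. The Green current of this automorphism has continuous potentials
[DG, \S1]. Applying (F4) to its pullback shows that $g^+$ is bounded, so
$N_f=\emptyset$. {\bf From now on $X$ is rational}, and the class of $\Omega$ is
integral.

\subsection{A recursive inequality}

Let $\pi:Y\to X$ be a finite composition of point blowups, possibly the identity.
We still write $f$ for the induced map of $Y$, which need not be 1-stable. Fix a
K\"ahler form $\Omega_Y$ with integral class and put
$d_n=\int_Y(f^n)^*\Omega_Y\wedge\Omega_Y$. Each of the nef classes $\{\Omega_Y\}$
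and $\pi^*\{\Omega\}$ is dominated, modulo pseudoeffective classes, by a multiple
of the other. Therefore
$$
c\lambda^{|n|}\leq d_n=d_{-n}\leq C\lambda^{|n|}.
$$
On a surface above $Y$ where the relevant iterates become morphisms to $Y$, let
$H_k=(f^k)^*\Omega_Y$. These forms are semipositive, and $H_i\cdot H_j=d_{i-j}$.
The next lemma is the simplest case of the inequalities in [X].

\begin{lem}\label{big}
For all large $s$ there is an integer $K_s\geq c\lambda^s$ such that a positive
multiple of $H_{k+s}+H_{k-s}-K_sH_k$ is the class of an effective divisor.
\end{lem}

\begin{proof}
For $\alpha=H_{k+s}+H_{k-s}-KH_k$ we have $\alpha^2\geq2d_{2s}-4Kd_s$ and
$\alpha\cdot H_k=2d_s-Kd_0$. Both are positive if $K/\lambda^s$ is small enough.
We conclude by Riemann--Roch.
\end{proof}

Let $\Sigma_Y$ be the union of the stagnant curves of $Y$, and let
$\Sigma=\Sigma_X$. A birational map collapses only finitely many curves. Hence a
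curve is stagnant if and only if its strict transform by an iterate of $f$, or by
a birational conjugacy, is stagnant, whenever that transform is a curve. Degrees
are computed with $\Omega_Y$, and points have degree $0$.

\begin{lem}\label{growth}
There are finitely many stagnant curves in $Y$. If the $f^n(D)$, $n\geq0$, include
infinitely many curves, then $\limsup_{n\to+\infty}(\deg f^n(D))^{1/n}>1$. The
same holds for $f^{-1}$.
\end{lem}

\begin{proof}
Fix $s$ with $K_s\geq3$. Let $Z\subset Y$ be the image of the divisor given by
Lemma \ref{big} for $k=0$, and let $\delta_n=\deg f^n(D)$. Intersecting this
divisor with the strict transform of $f^n(D)$ gives
\begin{equation}\label{rec}
\delta_{n+s}+\delta_{n-s}\geq3\delta_n,
\end{equation}
unless $f^n(D)$ is a curve contained in $Z$. If $D$ is stagnant, \eqref{rec} fails
where $\delta_n$ is maximal, so the orbit of $D$ contains a component of $Z$.
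There are thus finitely many stagnant orbits, each containing finitely many curves.

In the second statement $D$ is not periodic, so \eqref{rec} holds for all large
$n$. Along some residue class modulo $s$, the nonnegative integers $\delta_n$ are
positive infinitely often. Hence there are arbitrarily large $n$ with $\delta_n>0$
and $\delta_n\geq\delta_{n-s}$. By induction, \eqref{rec} gives
$\delta_{n+js}\geq2^j\delta_n$.
\end{proof}

\begin{cor}\label{orth}
If $f^{-1}$ collapses $D\subset X$ and $\{\omega^+\}\cdot D=0$, then $D$ is doubly
collapsed.
\end{cor}

\begin{proof}
By (F2), $\deg f^n(D)\leq\{\Omega\}\cdot f^n_*D$ grows at most polynomially. Apply
Lemma \ref{growth} and (F1).
\end{proof}

\subsection{A dichotomy}

We need to control mass near the stagnant curves. This is possible when their
intersection matrix is negative definite. For H\'enon maps no blowup achieves
this, but such maps fall under the second case below.

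\begin{pro}\label{dicho}
At least one of the following holds.
\begin{enumerate}
\item[(a)] There is a composition of blowups $\pi:Y\to X$, biholomorphic over
$X\setminus\Sigma$, such that $\Sigma_Y$ is empty or has negative definite
intersection matrix.
\item[(b)] One of $g^+$, $g^-$ is locally bounded on $X\setminus\Sigma$.
\end{enumerate}
\end{pro}

\begin{proof}
Suppose that (a) fails.

{\bf Step 1.} Choose $X_r\to X$ such that the $f^k$, $|k|\leq r$, lift to
morphisms $f^k:X_r\to X$. Then $\Sigma_{X_r}$ is not negative definite, for
otherwise we would obtain (a) by keeping only the blowups that lie over $\Sigma$.
The off-diagonal entries of its intersection matrix are nonnegative. By
Perron--Frobenius this matrix has a nonnegative eigenvector with nonnegative
eigenvalue. This gives an effective nef $\R$-divisor $P\neq0$ supported on
$\Sigma_{X_r}$.

The divisors $P_k=(f^k)_*P$ are supported on $\Sigma$. Their degrees
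$x_k=P\cdot H_k$ are positive by the Hodge index theorem. Lemma \ref{big}, with
$Y=X$, gives $x_{k+s}+x_{k-s}\geq K_sx_k$ for $|k|+s\leq r$. For $s$ large it
follows that $x_s\geq x_0$ or $x_{-s}\geq x_0$. With the corresponding sign,
induction gives
\begin{equation}\label{expo}
x_{\pm js}\geq(K_s-1)^{j-1}x_0\qquad(1\leq j\leq r/s).
\end{equation}

Since $P$ is nef, the negativity lemma gives $P\leq(f^k)^*P_k$. Pushing forward,
we get $P_{k+1}\leq f_*P_k$ and $P_{k-1}\leq f^*P_k$. For a divisor $Q$ supported
on $\Sigma$, let $\Lambda_+Q$ and $\Lambda_-Q$ be the parts of $f_*Q$ and $f^*Q$
supported on $\Sigma$. The $\Lambda_\pm$ are nonnegative matrices independent of
$r$, and $P_{\pm k}\leq\Lambda_\pm^kP_0$ for $0\leq k\leq r$. Letting $r\to\infty$
in \eqref{expo}, we see that one of them has spectral radius at least
$(K_s-1)^{1/s}$. Letting $s\to\infty$, one of them has spectral radius
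$\varrho\geq\lambda$. By symmetry we may assume it is $\Lambda_+$.

{\bf Step 2.} Let $Q\neq0$ be an effective eigenvector of $\Lambda_+$ for
$\varrho$. Then $f_*Q=\varrho Q+Q'$, where $Q'$ is effective and has no stagnant
component. Since $f_*^nQ\geq\varrho^nQ$, (F2) shows that $\{\omega^+\}\cdot Q>0$.
But
$$
(\lambda-\varrho)\,\{\omega^+\}\cdot Q=\{\omega^+\}\cdot Q'\geq0.
$$
Hence $\varrho=\lambda$, and every component of $Q'$ is orthogonal to
$\{\omega^+\}$. Such a component is not the strict transform of a component of
$Q$, so it is collapsed by $f^{-1}$. By Corollary \ref{orth} it would be stagnant.
Therefore $Q'=0$ and $f_*Q=\lambda Q$.

After scaling $Q$ we can write $[Q]=\omega^-+dd^cv$ with $v$ smooth off $\Sigma$.
Now (F4) gives (b).
\end{proof}

\section{Integrability off the stagnant curves}

The aim of this section is the following result.

\begin{thm}\label{local}
The function $g^+$ is locally integrable on $X\setminus\Sigma$ with respect to
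$T^-\wedge\Omega$.
\end{thm}

Let $\pi:Y\to X$ be a composition of blowups and let $U=Y\setminus\Sigma_Y$. For a
positive $(1,1)$-current $S$ we write $\|S\|_A=\int_AS\wedge\Omega_Y$.

\subsection{A Liouville theorem}

The first two steps of the next proof adapt standard arguments on positive
$dd^c$-closed currents. Compare [Ba] and [DNS, Corollary 2.4].

\begin{pro}\label{liouville}
Let $(S_j)_{j\in\Z}$ be positive $dd^c$-closed $(1,1)$-currents on $U$ with
$\|S_j\|_U\leq M$ for all $j$. Assume that $(f^j)^*S_j=S_0$ on every open subset of
$U$ which $f^j$ maps biholomorphically into $U$. Then $S_0=0$.
\end{pro}

\begin{proof}
Since $Y$ is compact,
\begin{equation}\label{test}
\int S_0\wedge dd^c\phi=0
\end{equation}
for every smooth function $\phi$ on $Y$ which is constant near $\Sigma_Y$. Given a
curve $Z\supset\Sigma_Y$, let $\psi_Z$ be a small positive multiple of
$\log\|s_Z\|$, where $s_Z$ is a section defining $Z$. Then $\psi_Z$ tends to
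$-\infty$ along $Z$, and $-\Omega_Y\leq dd^c\psi_Z\leq\Omega_Y$ off $Z$. Assume
that $S_0\neq0$.

{\bf Step 1.} \emph{$S_0$ charges a curve.} By Lemma \ref{big} and the
Poincar\'e--Lelong formula there is a function $\psi_0$, smooth and bounded above
outside some curve $Z\subset Y$, with $dd^c\psi_0=K_s\Omega_Y-H_s-H_{-s}$ there.
Enlarge $Z$ so that it contains $\Sigma_Y$ and $f^{\pm s}$ map $Y\setminus Z$
biholomorphically into $U$. Then $\int_{Y\setminus Z}S_0\wedge H_{\pm s}\leq M$.

Set $\psi=\psi_0+\psi_Z$. Let $\chi$ be smooth, convex, nondecreasing and constant
near $-\infty$, with $\chi'\leq1$. By \eqref{test},
$$
0=\int S_0\wedge dd^c\chi(\psi)\geq
\int_{Y\setminus Z}\chi'(\psi)\,S_0\wedge\big((K_s-1)\Omega_Y-H_s-H_{-s}\big).
$$
Letting $\chi'$ increase to $1$ gives $(K_s-1)\|S_0\|_{Y\setminus Z}\leq2M$. Take
$s$ so large that $2M<(K_s-1)\|S_0\|_U$. Then $S_0$ charges a component $D$ of $Z$
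which is not stagnant.

{\bf Step 2.} \emph{The restriction of $S_0$ to $D$ is a multiple of $[D]$.} We
first claim that for every curve $Z\supset\Sigma_Y$ and every smooth $\phi$ on $Y$,
\begin{equation}\label{ext}
\int_{Y\setminus Z}S_0\wedge dd^c\phi=0.
\end{equation}
Let $\kappa$ be smooth, convex and zero near $-\infty$, with $\kappa'$ bounded and
$\kappa''\geq1$ on $[-2,-1]$. Applying \eqref{test} to $t\kappa(\psi_Z/t)$ yields
$$
\int_{\{-2t\leq\psi_Z\leq-t\}}S_0\wedge d\psi_Z\wedge d^c\psi_Z\leq Ct.
$$
Let $\xi_t=\xi(\psi_Z/t)$, where $\xi$ is smooth, zero on $]-\infty,-2]$ and equal
to $1$ on $[-1,+\infty[$. Expand $\int S_0\wedge dd^c(\xi_t\phi)=0$. The term
containing $dd^c\xi_t$ is $O(t^{-1})$, and the cross terms are $O(t^{-1/2})$ by the
Cauchy--Schwarz inequality. Letting $t\to\infty$ proves \eqref{ext}.

Subtracting the identities \eqref{ext} for $\Sigma_Y$ and for $\Sigma_Y\cup D$, we
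find that $S'=\mathbf 1_{D\cap U}S_0$ is a positive $dd^c$-closed current on all of
$Y$. Near a smooth point of $D$, choose coordinates with $D=\{w=0\}$. Testing
against $\phi|w|^2$ gives $S'\wedge dd^c|w|^2=0$. By positivity $S'=h[D]$ there,
where $h\geq0$ is a distribution on $D$, and $h$ is harmonic because $dd^cS'=0$.
The smooth part of $D$ is a compact Riemann surface minus a finite set, so $h$ is
constant. This constant is not zero: otherwise $S'$ would have finite support, and
testing against a function that is strictly plurisubharmonic near the support would
give $S'=0$.

{\bf Step 3.} If $f^j(D)$ is a curve, it is not stagnant, and $f^j$ is a local
biholomorphism into $U$ at all but finitely many points of $D$. Hence
$h\deg f^j(D)\leq\|S_j\|_U\leq M$ for every $j\in\Z$. This contradicts Lemma
\ref{growth}.
\end{proof}

\subsection{A uniform mass bound}

For $n\geq0$ set $T_n^\pm=\lambda^{-n}(f^{\pm n})^*\pi^*\Omega$. These are positive
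closed currents on $Y$ with $L^1$ coefficients and uniformly bounded mass. Write
$$
T_n^\pm=\omega_n^\pm+dd^cu_n^\pm,\qquad\sup_Yu_n^\pm=0,
$$
with $\omega_n^\pm$ harmonic. The $\omega_n^\pm$ are bounded in
$\mathcal C^\infty$, so the $u_n^\pm$ form a relatively compact family in $L^1(Y)$.
Moreover $u_n^\pm$ is smooth outside a finite set $I$, and
$u_n^\pm\geq C_n\log\dist(\cdot,I)-C_n$. Indeed, on a resolution of $f^{\pm n}$ the
current $dd^cu_n^\pm$ is a smooth form plus an exceptional divisor. Define
$$
S_{n,m}=-u_n^+\,T_m^-\geq0.
$$
These currents have two basic properties.

\begin{enumerate}
\item[(i)] \emph{The mass $\|S_{n,m}\|_Y$ stays bounded when one of $n,m$ stays
bounded.} By Lelong's inequality, a positive closed current $T$ has mass at most
$Cr^2\|T\|_Y$ in a ball of radius $r$. This settles the case where $n$ is bounded.
The other case follows because Stokes' theorem gives
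$\int u_n^+T_m^-\wedge\Omega_Y=\int u_m^-T_n^+\wedge\Omega_Y+O(1)$.
\item[(ii)] \emph{For smooth $\phi$, $|\int S_{n,m}\wedge dd^c\phi|\leq
C\sup|\phi|$.} Indeed $dd^cS_{n,m}=\omega_n^+\wedge T_m^--T_n^+\wedge T_m^-$, and
the positive measure $T_n^+\wedge T_m^-$ has mass $\int\omega_n^+\wedge T_m^-$.
\end{enumerate}

\begin{pro}\label{bound}
If $\Sigma_Y$ is empty or negative definite, then the $S_{n,m}$ have uniformly
bounded mass on each compact subset of $U$.
\end{pro}

\begin{proof}
{\bf Step 1.} By negative definiteness there is an effective divisor $E$ with
support $\Sigma_Y$ which has negative intersection with each of its components.
Thus $\mathcal O(-E)$ is ample on $\Sigma_Y$, and so it has a smooth metric with
positive curvature near $\Sigma_Y$ (see [DP, Proposition 3.3]). For a suitable
multiple $\varphi$ of $\log\|s_E\|$ and an open neighborhood $W$ of $\Sigma_Y$, we
get $dd^c\varphi\geq\Omega_Y$ on $W\setminus\Sigma_Y$ and
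$dd^c\varphi\geq-C\Omega_Y$ on $K:=Y\setminus W$. If $\Sigma_Y$ is empty, take
$\varphi=0$ and $K=Y$.

Apply (ii) to $\chi(\varphi)$, where $\chi$ is smooth, convex and constant near
$-\infty$, with $\chi'=1$ on $[-t,+\infty[$. We obtain
\begin{equation}\label{near}
\|S_{n,m}\|_{\{\varphi>-t\}}\leq C\|S_{n,m}\|_K+C_t,
\end{equation}
where $C$ does not depend on $t$. It therefore suffices to bound
$$
M_N:=\max_{n+m\leq N}\|S_{n,m}\|_K.
$$

{\bf Step 2.} Suppose that $M_N\to\infty$, and let $(n,m)=(n_N,m_N)$ achieve the
maximum. By (i), both $n_N$ and $m_N$ tend to infinity. So for fixed $j\in\Z$ and
$N$ large, $S_{n-j,m+j}$ is defined and has mass at most $M_N$ on $K$. By
\eqref{near} and a diagonal argument, we may assume that
$$
M_N^{-1}S_{n-j,m+j}\longrightarrow S_j\quad\text{on }U,\text{ for every }j\in\Z.
$$
The $S_j$ are positive. They satisfy $\|S_j\|_U\leq C$ by \eqref{near}, and they
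are $dd^c$-closed by (ii). Since $K$ is compact in $U$, we also have
$\|S_0\|_K\geq1$.

Suppose that $f^j$ maps an open set $V\subset U$ biholomorphically into $U$. On $V$,
$$
T_n^+=\lambda^{-j}(f^j)^*T_{n-j}^+\quad\text{and}\quad
T_m^-=\lambda^{j}(f^j)^*T_{m+j}^-.
$$
By the first identity, the functions $w_n=u_n^+-\lambda^{-j}u_{n-j}^+\circ f^j$
have locally uniformly bounded $dd^c$ on $V$. They are also bounded in
$L^1_{loc}(V)$, so they are locally uniformly bounded. By the second identity,
$$
(f^j)^*S_{n-j,m+j}-S_{n,m}=w_nT_m^-.
$$
Dividing by $M_N$ and passing to the limit gives $(f^j)^*S_j=S_0$ on $V$. This
contradicts Proposition \ref{liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
A point near which $g^+$ is bounded is clearly not in $N_f$. The same holds for a
point near which $g^-$ is bounded, by the Chern--Levine--Nirenberg inequality
[De, III.3]. This settles case (b) of Proposition \ref{dicho}.

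In case (a), regard $X\setminus\Sigma$ as an open subset of $U$. There
$T_n^\pm\to c_\pm T^\pm$ by (F3). Along a subsequence, $\omega_n^+$ converges and
$u_n^+$ tends in $L^1(Y)$ to a quasi-plurisubharmonic (qpsh) function $u$. The
difference $u-c_+g^+$ is smooth on $X\setminus\Sigma$, since its $dd^c$ is.

Let $\xi\geq0$ be a test function on $X\setminus\Sigma$, and let $w>u$ be
continuous on $Y$. By Hartogs' lemma $u_n^+\leq w$ for large $n$. Hence
$$
c_-\int\xi\,(-w)\,T^-\wedge\Omega\leq\sup_n\int\xi\,S_{n,n}\wedge\Omega<\infty,
$$
by Proposition \ref{bound}. We conclude by letting $w$ decrease to $u$.
\end{proof}

\section{The canonical invariant measure}

It remains to show that integrability propagates along curves. This is a
Hartogs-type statement which involves no dynamics.

\begin{lem}\label{hartogs}
Let $u\leq0$ be qpsh and let $T$ be a positive closed $(1,1)$-current on $X$. Let
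$N$ be the set of points near which $u\notin L^1(T\wedge\Omega)$. If $N$ is
contained in a compact curve $Z$, then $N$ is a union of irreducible components of
$Z$.
\end{lem}

\begin{proof}
Let $Z_0$ be the union of the components contained in $N$, and $Z_1$ the union of
the others. Suppose that $x\in N\setminus Z_0$. Remove from each component of $Z_1$
a point outside $N$. The remaining curve is Stein, so it has a Stein neighborhood
$V$ [Siu], and $V$ contains the compact set $N\cap Z_1$. Choose $h$ holomorphic on
$V$, with $h(x)=2$ and $h=0$ on the finite set $Z_0\cap Z_1$. Adding a small
strictly plurisubharmonic function to $|h|^2-2$ gives a smooth strictly
plurisubharmonic $\rho$ with $\rho(x)>0$ and $\rho<0$ on $Z_0\cap Z_1$.

Let $\kappa$ be smooth and convex, zero on $]-\infty,0]$, with $\kappa'>0$ on
$]0,+\infty[$. There is a smooth function $\phi$ on $X$ equal to $\kappa(\rho)$
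near $N\cap Z_1$ and to $0$ near $Z_0$. It is plurisubharmonic near $N$, and
strictly so at $x$. Thus $dd^c\phi\geq(c\mathbf 1_B-C\mathbf 1_K)\Omega$, where $B$
is a ball around $x$ and $K$ is a compact set disjoint from $N$.

For $u_k=\max(u,-k)$, the measures $dd^cu_k\wedge T$ have uniformly bounded mass.
Therefore
$$
c\int_B(-u_k)\,T\wedge\Omega\leq
C\int_K(-u)\,T\wedge\Omega-\int\phi\,dd^cu_k\wedge T
$$
is bounded as $k\to\infty$. This contradicts $x\in N$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Lemma \ref{growth} and Theorem \ref{local}, $N_f$ is contained in the compact
curve $\Sigma$. Lemma \ref{hartogs} gives Theorem A, and the first assertion of
Theorem B follows.

For the second assertion we apply [DG, Theorem B]. The proof there uses the
normalization $\{\omega^+\}\cdot f(p)>0$ for $p\in I_f$, together with its analogue
for $f^{-1}$. By Corollary \ref{orth} this is automatic when no curve is doubly
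collapsed.
\end{proof}

The same proof gives the following statement, which allows periodic curves.

\begin{cor}\label{mixing}
Suppose that no curve is doubly collapsed, and that each periodic curve contains a
point near which $g^+$ or $g^-$ is bounded. Then {\rm(L)} holds, and $\mu_f$ is
invariant and mixing and gives no mass to curves.
\end{cor}

\begin{ques}
Can the assumption on periodic curves be dropped?
\end{ques}

\section{Examples}

We now prove Theorem C. As in Favre's example [F], recurrence is produced by an
irrational rotation on an invariant line. The new feature is a doubly collapsed
line. Here $\Omega=\omega^\pm$ is the Fubini--Study form.

\subsection{The maps and their stagnant curves}

Put $b=2\cos\pi\theta$ and $\ell_k=-\log|\sin k\pi\theta|$. We have
$f=A\circ\sigma$, where $A(x,y)=(b-x,2y)$ and $\sigma$ is the involution
$$
\sigma[t:x:y]=[x^d-y^d:tx^{d-1}:tx^{d-2}y].
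$$
Let $L=\{t=0\}$ be the line at infinity and let $\Delta=\{y=0\}$. Let $p=(0,0)$ and
$q=A(p)$, and set $J=L\cap\{x^d=y^d\}$. Note that $J$ and $A(J)$ are disjoint
subsets of $L\setminus\Delta$. The formulas give the following facts.

\begin{itemize}
\item $I_f=\{p\}\cup J$ and $I_{f^{-1}}=\{q\}\cup A(J)$.
\item The map $f$ collapses $L$ to $q$, and the lines $x^d=y^d$ to the points of
$A(J)$. If $d\geq3$ it also collapses $\{x=0\}$ to $q$. It collapses no other
curve. After blowing up $q$, it maps $L$ onto the exceptional curve.
\item The map $f$ acts on $\Delta$ by $R(x)=b-1/x$, which is conjugate to the
rotation of angle $2\pi\theta$. We have $R(p)=L\cap\Delta$, $R^2(p)=q$ and
$\dist(R^i(p),R^j(p))\asymp|\sin(i-j)\pi\theta|$. At the points of $\Delta$ other
than $p$ and $R(p)$, $f$ is a local biholomorphism.
\item The map $A^{-1}f^{-1}A=A^{-1}\sigma$ is given by the same formula as $f$,
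with the factor $2$ in the second coordinate replaced by $1/2$. So the facts above
have counterparts for $f^{-1}$, with the roles of $p$ and $q$ exchanged.
\end{itemize}

Since $f(A(J))=\{q\}$ and the forward orbit of $q$ never meets $p$, the map $f$ is
1-stable and $\lambda=d$. The line $L$ is doubly collapsed.

\begin{lem}\label{curves}
The line $L$ is the only doubly collapsed curve, and the other curves collapsed by
$f$ or $f^{-1}$ are not stagnant. Every periodic curve contains a fixed point of
$R$, and $g^-$ is bounded near these two points. Consequently $N_f\subset L$.
\end{lem}

\begin{proof}
A curve $D\neq L$ collapsed by $f$ passes through $p$, so $f^{-j}(D)$ contains
$R^{-j}(p)$ for all $j\geq0$. The curves collapsed by $f^{-1}$ meet $\Delta$ only
at $R(p)$ or $R^2(p)$. Hence every $f^{-j}(D)$ is a curve. As $D$ is not periodic,
it is not stagnant. The case of $f^{-1}$ is symmetric. The orbit of a doubly
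collapsed curve contains a curve collapsed by $f$, so the first sentence follows.

The orbit of a periodic curve $D\neq\Delta$ meets $\Delta$ in a finite set. Let
$a\in D\cap\Delta$. By (F1), either all forward or all backward iterates of $f$ are
holomorphic at $a$. The corresponding half-orbit of $a$ stays in that finite set,
so $a$ is fixed by $R$.

The fixed points of $R$ are $x=e^{\pm i\pi\theta}$. At each of them the multiplier
of $f$ normal to $\Delta$ is $2/x^2$, of modulus $2$. Let $z$ be a local coordinate
linearizing $R$. Near the fixed point, $(z',y')=f^{-1}(z,y)$ satisfies
$|y'|\leq\frac34|y|$ and $|z'|\leq|z|+C|y|$. Thus $|z|+4C|y|$ does not increase
under $f^{-1}$, and the series defining $g^-$ converges uniformly near the point.
The last assertion follows from Theorem A.
\end{proof}

\subsection{The exact threshold on $\P^2$}

\begin{proof}[Proof of Theorem C(1)]
For $n\geq1$ we have $f^{-n}I_f=\{R^{-n}(p),R^{1-n}(p)\}$, so
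$$
-\log\dist(I_{f^{-1}},f^{-n}I_f)=\max(\ell_{n+1},\ell_{n+2})+O(1).
$$
If $\sum d^{-2k}\ell_k<\infty$, then [DG, Theorem 4.1], applied to $f$ and
$f^{-1}$, gives $\nabla g^\pm\in L^2$. This implies (L) [DG, \S5.1].

Assume now that the series diverges. Let $\mathcal K$ be the set of denominators
$k\geq3$ of the continued fraction convergents of $\theta$. For $k\in\mathcal K$ we
have $|\sin j\pi\theta|\geq1/k$ when $0<j<k$, and $\ell_j\leq\ell_k$ for all $j>0$
smaller than the next denominator. In particular
$\sum_{k\in\mathcal K}d^{-2k}\ell_k=\infty$. Set
$$
\rho=\log\frac{|t|}{\|(t,x,y)\|},\qquad\rho_k=\max(\rho,-\ell_k),\qquad
v=\sum_{k\in\mathcal K}d^{-k}\rho_k.
$$

{\bf Step 1.} \emph{We have $g^\pm\leq v+C$.} Let $F$ be a homogeneous lift of $f$
with $\|F\|\leq1$ on the unit sphere. On this sphere we may take
$\gamma^+=d^{-1}\log\|F\|$. The chordal distance satisfies
$\dist([w],[w'])\leq\|w-w'\|/\max(\|w\|,\|w'\|)$. Since $F$ differs by $O(|t|)$
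from a multiple of a lift of $q$, it follows that
$$
\log\dist(f(\cdot),q)\leq\rho-d\gamma^++C.
$$
Let $k\in\mathcal K$. At the points $a'=R^j(p)$, $2\leq j<k$, we have
$\|F\|\geq ck^{1-d}$, and hence $\dist(f(a),f(a'))\leq Ck^{d-1}\dist(a,a')$ for all
$a\notin I_f$. Also $\dist(R^k(p),p)\leq Ce^{-\ell_k}$. Combining these estimates,
$$
\log\dist(f^{k-1}(\cdot),p)\leq\rho_k-d\gamma^++Ck\log k.
$$
Since $F$ vanishes at $p$, we have $\gamma^+\leq d^{-1}\log\dist(\cdot,p)+C$. All
terms of the series for $g^+$ are nonpositive, so
$$
g^+\leq\gamma^++\sum_{k\in\mathcal K}d^{1-k}\gamma^+\circ f^{k-1}
\leq\Big(1-\sum_{k\in\mathcal K}d^{1-k}\Big)\gamma^++v+C\leq v+C.
$$
The same argument applies to $A^{-1}\sigma$. As $\rho\circ A-\rho$ is bounded, it
gives $g^-\leq v+C$.

{\bf Step 2.} Let $v_n\geq v$ be the partial sum of $v$ over $k\leq n$. It is
bounded, and $\Omega+dd^cv_n\geq0$. By Stokes' theorem and Step 1,
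\begin{align*}
\int(-v_n)\,T^-\wedge\Omega
&\geq\int(-g^-)(\Omega+dd^cv_n)\wedge\Omega-C\\
&\geq\int(-v_n)(\Omega+dd^cv_n)\wedge\Omega-C
\ \geq\ \int dv_n\wedge d^cv_n\wedge\Omega-C,
\end{align*}
with constants independent of $n$. Now $d\rho_j\wedge d^c\rho_k\geq0$, and
$\int d\rho_k\wedge d^c\rho_k\wedge\Omega\geq c\ell_k-C$ because $\rho$ has a
logarithmic pole along $L$. The right side is therefore at least
$c\sum_{k\in\mathcal K,\,k\leq n}d^{-2k}\ell_k-C$, which tends to infinity.

So $v\notin L^1(T^-\wedge\Omega)$. As $v$ is locally bounded off $L$, Lemma
\ref{hartogs} shows that it fails to be integrable near every point of $L$. By
Step 1 we get $L\subset N_f$, and Lemma \ref{curves} gives equality.
\end{proof}

\subsection{Changing the surface}

\begin{proof}[Proof of Theorem C(2)]
Let $d=2$, and use $\xi=x+y$, $\eta=x-y$ as coordinates on $\P^1\times\P^1$. Then
$\sigma(\xi,\eta)=(1/\eta,1/\xi)$ is an automorphism, and the linear part of $A$
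has no zero entry. Hence $I_f=\{p\}$ and
$I_{f^{-1}}=\{(\infty,\infty)\}=\{R(p)\}$, so $f$ is 1-stable. It collapses only
$\{\xi=0\}$ and $\{\eta=0\}$, which are not stagnant. Thus no curve is doubly
collapsed.

The two rulings at infinity are collapsed by $f^{-1}$, so every periodic curve
comes from $\P^2$. As in Lemma \ref{curves}, it contains a point near which $g^-$
is bounded. Corollary \ref{mixing} applies.
\end{proof}

\begin{proof}[Proof of Theorem C(3)]
Let $d\geq3$. Let $h:\P^2\dashrightarrow X'$ be birational, with $X'$ smooth and
$f'=hfh^{-1}$ 1-stable. It suffices to show that some $hf^j$, $j\in\Z$, does not
collapse $L$. Indeed, $hf^j$ is then a conjugacy which is biholomorphic near a
general point of $L$. There it identifies the Green currents of $f$ with positive
multiples of those of $f'$ [BD, \S2], so $N_{f'}\neq\emptyset$ by part (1).

Write $a_j=R^{j+1}(p)$, so that $a_{-1}=p$, $a_1=q$ and $f^j(L)=a_j$ for $j\neq0$.
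The line $D=\{x=0\}$ passes through $p$ and is collapsed by $f$ to $q$. The line
$D'=A(D)$ is collapsed by $f^{-1}$ to $p$. By Lemma \ref{curves}, the $f^{-i}(D)$,
$i\geq0$, are distinct curves, and so are the $f^i(D')$.

{\bf Step 1.} \emph{$h$ does not collapse $\Delta$.} Suppose that $h(\Delta)$ is a
point $o$. By (F1) and symmetry we may assume that $f'$ is holomorphic at $o$, and
then $f'(o)=o$. Fix $j>0$ such that $h$ is holomorphic at $a_{-j}$. Then
$hf^n=f'^nh$ is holomorphic at $a_{-j}$ for all $n\geq0$. Since $f^{-i-j}$
collapses $f^i(D')$ to $a_{-j}$, the map $h=(hf^{i+j})\circ f^{-i-j}$ collapses
every $f^i(D')$. This is impossible.

It follows that $h$ is a local biholomorphism at $a_j$ for all large $|j|$. Suppose
now that each $hf^j$ collapses $L$ to a point $x_j$.

{\bf Step 2.} \emph{If $x_j\notin I_{f'}^\infty$, then $hf^{j-1}$ is a local
biholomorphism at $q$.} For large $n$, the map $hf^{n-1}$ is a local biholomorphism
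at $q$ with value $x_n$, and $f'^{\,n-j}$ is holomorphic at $x_j$ with value $x_n$.
So
$$
\psi:=(hf^{j-1})^{-1}=(hf^{n-1})^{-1}\circ f'^{\,n-j}
$$
is holomorphic at $x_j$ with value $q$. If $\psi$ were not a local biholomorphism,
then by Zariski's factorization theorem it would lift holomorphically, near $x_j$,
to the blowup of $q$. The map $f=\psi\circ hf^j$ would then send $L$ to a single
point of the exceptional curve, which is not the case.

Symmetrically, if $x_{j-1}\notin I_{f'^{-1}}^\infty$, then $hf^j$ is a local
biholomorphism at $p$.

{\bf Step 3.} Choose $i\geq0$ such that $hf^{-i}(D)$ is a curve. For large $j$,
$f'^{\,i+j}$ collapses this curve to $h(a_j)=x_j$. Hence
$x_j\in I_{f'^{-1}}^\infty$, and so $x_j\notin I_{f'}^\infty$. Symmetrically,
$x_{-j}\in I_{f'}^\infty$ for large $j$. We can therefore choose $j\in\Z$ with
$x_{j-1}\in I_{f'}^\infty$ and $x_j\notin I_{f'}^\infty$.

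By (F1) and Step 2, $hf^j$ is a local biholomorphism at $p$, and $hf^{j-1}$ is
holomorphic at $q$. But then $hf^j=hf^{j-1}\circ f$ collapses the line $D$, which
passes through $p$. This contradiction completes the proof.
\end{proof}

\end{document}
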